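# Optimal measure controls concentrate on curves: the contact force in the planar biharmonic obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular part of the contact force in the planar biharmonic obstacle problem is a density with respect to length on countably many $C^1$ curves. No assumption is made on the contact set. Consequently, optimal measure-valued controls and state-constraint multipliers for the Laplacian have no Cantor part when the data are regular. The proof rests on a classification of entire solutions of at most cubic growth: their contact force is carried by an ellipse, a parabola, or a degenerate form of these. We also show that the Caffarelli–Friedman $C^2$ theorem fails in every dimension $n\ge3$.

## 1. Introduction

Clason and Schiela [CS] study the problem of minimizing $\frac12\|Y-Y_d\|_{L^2}^2$ subject to $-\Delta Y=\mu\ge0$. They prove that an optimal Radon measure exists. In the interior of the control and observation regions, its adjoint state satisfies
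$$-\Delta p=Y-Y_d,\qquad p\ge0,\qquad p=0\ \text{ on }\operatorname{supp}\mu .$$
Their planar computations show controls made of line measures and a distributed part, and they conclude that controls concentrate on lower-dimensional manifolds. We prove a precise form of this conclusion.

Since $\Delta^2p=\Delta Y_d+\mu$, the question concerns the obstacle problem for a plate. A *solution* in an open set $O\subset\mathbb R^2$ is a continuous function $u$ such that
$$u\ge0,\qquad \Delta^2u=f+\mu,\qquad \mu\ge0,\qquad u=0\ \text{ on }\operatorname{supp}\mu, \tag{1}$$
where $f\in L^\infty_{\rm loc}(O)$. If $U$ minimizes $\int|\Delta U|^2$ above an obstacle $\psi$, then $u=U-\psi$ satisfies (1) with $f=-\Delta^2\psi$.

**Previous results.**

- Frehse [F] proved $C^{1,1}$ regularity in all dimensions. Caffarelli and Friedman [CF] proved $C^2$ regularity in the plane. They also showed that the contact set lies on a $C^1$ curve near points where $\Delta u>0$.
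- At points where $\Delta u=0$, Aleksanyan [A] proved free boundary regularity for $f=0$, assuming that $u$ is almost one-dimensional, vanishes on one side, and has an NTA positivity set. She lists the characterization of blow-ups as open.
- Schild [Sc] analysed the thin problem, where contact is confined in advance to a line. See [DH] for a survey.
- In optimal control, sparse controls and state-constraint multipliers belong to $H^{-1}$ under mild assumptions [PV, CMV]. This allows planar fractal measures of any positive dimension. Bergounioux and Kunisch [BK] obtained a decomposition into distributed and interface parts, assuming that the active set is regular.

Call a measure *rectifiable* if it equals $\theta\,\mathcal H^1|_\Sigma$, where $\Sigma$ is covered by countably many $C^1$ curves. Lipschitz curves give the same class of measures.

**Theorem A.** *For every solution of (1),*
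$$\mu=-f\,\mathbf 1_{\{u=0\}}\,\mathcal L^2+\theta\,\mathcal H^1|_\Sigma ,$$
*where the second term is a nonnegative rectifiable measure.*

**Corollary.** *In two dimensions the following hold in the interior of the control and observation regions.*

1. *If $\Delta Y_d\in L^\infty_{\rm loc}$, the optimal control of [CS] is $-\Delta Y_d\,\mathbf 1_{\{p=0\}}\mathcal L^2$ plus a rectifiable measure.*
2. *The same holds for signed controls with cost $\beta\|\mu\|_{\mathcal M}$, $\beta>0$, as in [CCK], with $\{|p|=\beta\}$ in place of $\{p=0\}$ and a signed density $\theta$.*
3. *If $Y_d,\Delta^2\psi\in L^\infty_{\rm loc}$, the multiplier for minimizing $\frac12\|Y-Y_d\|_{L^2}^2+\frac\alpha2\|\Delta Y\|_{L^2}^2$ under $Y\ge\psi$ is a locally bounded function plus a rectifiable measure.*

To see this, apply Theorem A to $p$, locally to $\beta\pm p$, and to $\alpha(Y-\psi)$, respectively.

A *cubic solution* is a solution in $\mathbb R^2$ with $f=0$ and $u\le C(1+|z|)^3$.

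**Theorem B.** *If $u$ is a cubic solution and $\mu\neq0$, then $\operatorname{supp}\mu$ is a segment, a half-line, a line, two parallel lines, an ellipse, or a parabola. Moreover, $u$ vanishes on the convex hull of $\operatorname{supp}\mu$.*

No homogeneity, symmetry or topological assumption is needed. Theorem B is a fourth-order counterpart of Sakai's classification of null quadrature domains [Sa].

**Theorem C.** *For every $n\ge3$ there is a $C^\infty$ obstacle in a ball of $\mathbb R^n$ for which a solution of the biharmonic obstacle problem is not $C^2$ in the interior.*

The main new tool is the family of functions $\ell(\Delta u+c)-2\nabla\ell\cdot\nabla u$, with $\ell$ affine and $c\ge0$. Their positive and negative parts are subharmonic, which substitutes for the missing maximum principle. We do not claim that $\Sigma$ is closed, and we leave the analogue of Theorem A for $n\ge3$ open.

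## 2. Preliminaries

Write $z=x+iy$, $\partial=\partial_z$, $w=\Delta u$ and $\Lambda=\operatorname{supp}\mu$. Let $A=D^2u-\frac w2I$, with eigenvalues $\pm\lambda$, $\lambda\ge0$. Let $\Gamma=\frac1{8\pi}|z|^2\log|z|$ be the fundamental solution of $\Delta^2$.

If $\Delta^2v=f+\nu$ in $B_2$ with $\nu\ge0$, then for $r<2$,
$$\nu(B_r)+\|v\|_{W^{2,4}(B_r)}\le C_r\big(\|v\|_{L^1(B_2)}+\|f\|_\infty\big). \tag{2}$$
Indeed, a cutoff bounds the mass, and subtracting the potential leaves a biharmonic function. Thus locally bounded sequences of solutions with $f_k\to0$ have subsequences converging in $C^1_{\rm loc}$ to solutions, and the measures converge weakly.

For a solution in $B_{2R}$ with $R\ge1$,
$$\sup_{B_R}u\le CR^2\Big(\sup_{B_1}u+\int_{1/2}^{2R}\mu(B_s)\frac{ds}s+R^2\|f\|_\infty\Big). \tag{3}$$
To prove this, integrate $\Delta w=f+\mu$ to bound the circular means of $w$ from above, using (2) at unit scale. Then integrate $\Delta u=w$ to bound the means of $u$. Since $u\ge0$, this is an $L^1$ bound, and (2) applies.

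**Lemma 1 ([CF]).** *Every solution is $C^2$, and $\mu$ has no atoms. On $\Lambda$ the Hessian is nonnegative and has rank at most one.*

*Proof.* We recall the argument. Locally $u$ is $\Gamma*\mu$ plus a $C^3$ function, so $w$ has an upper semicontinuous representative. It is nonnegative on $\Lambda$, since otherwise $u$ would be strictly superharmonic near a minimum. Hence $\mu$ has no atoms and $\Lambda$ has no isolated points. The traceless part of $D^2\Gamma$ is bounded, so $A$ is continuous.

Each point of $\Lambda$ is a Lebesgue point of $w$. Therefore $u$ has a second-order expansion there, with Hessian $\frac w2I+A\ge0$. This matrix is singular because the zero is not isolated. So $w=2\lambda$ on $\Lambda$. By the continuity principle, a logarithmic potential whose restriction to the support of its measure is continuous is continuous everywhere. ∎

The next lemma is Carleman's inequality, a version of the multiphase Alt–Caffarelli–Friedman formula.

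**Lemma 2.** *Let $v_1,\dots,v_m\ge0$, $m\ge2$, be subharmonic in a disc centred at $0$ or in the plane, with $v_iv_j=0$ a.e. for $i\ne j$. Put $I_j(r)=\Delta(v_j^2)(B_r)$. Then*
$$J(r)=r^{-m^2}\prod_jI_j(r)$$
*is nondecreasing. If $J$ is a positive constant, each $v_j$ is a positive multiple of $r^{m/2}\sin\frac m2(\vartheta-\vartheta_j)$ on a sector of opening $2\pi/m$, and vanishes elsewhere.*

*Proof.* Let $t=\log r$ and $N_j=\int v_j^2\,d\vartheta$, so that $N_j'=I_j$. Where $J>0$, put $k_j=\pi/|\{\vartheta:v_j>0\}|$. Wirtinger's inequality gives
$$N_j''\ge2\int\big((\partial_tv_j)^2+k_j^2v_j^2\big)\,d\vartheta\ge2k_jN_j'.$$
Disjointness gives $\sum2k_j\ge m^2$. Equality throughout forces $k_j=m/2$, $\partial_tv_j=k_jv_j$, and equality in Wirtinger's inequality. ∎

Since $I_j(r)\le C\sup_{B_{2r}}v_j^2$, such functions on the plane, if all nonzero, cannot all be $o(|z|^{m/2})$.

We often apply this as follows. If $h$ is continuous on the plane and $h^\pm$ are subharmonic, then $|h|\mathbf 1_D$ is subharmonic for each nodal domain $D$. Thus nodal domains are unbounded, and having $m\ge2$ of them excludes $h=o(|z|^{m/2})$.

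**Lemma 3.** *A cubic solution satisfies $\nabla u=O(|z|^2)$ and $w=O(|z|)$ at infinity. If, outside a compact set, $\Lambda$ lies in a sector of opening $\pi/2$, then $\nabla u=o(|z|^2)$ and $w=o(|z|)$.*

*Proof.* Since $w\ge0$ on $\Lambda$, the function $|w|$ is subharmonic. The first claim follows from (2).

Suppose the sector is $\{|y|\le x\}$. Test $\Delta w=\mu$ with $\operatorname{Re}(1/z)$, cut off at a fixed large radius and at radius $R$. The error terms stay bounded as $R\to\infty$, so $\int_{|z|>1}|z|^{-1}d\mu<\infty$. Hence $\mu(B_R)=o(R)$. Now use (3) and (2). ∎

## 3. Measures on a line

We use the following observation. Suppose that, in a disc centred at $0$, we have $v\in H^2$, $v(x,0)=0$ and $y\Delta^2v=0$. Then $\Delta^2v$ is even in $y$, so the odd part of $v$ is biharmonic. The even part is biharmonic in each half-disc, with zero value and normal derivative on the axis. Thus $v$ is analytic up to the axis from each side, and
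$$v=yq+b|y|^3+O(|z|^4),\qquad \deg q\le2. \tag{4}$$
The coefficients and the remainder are controlled by $\|v\|_\infty$. The measure $\Delta^2v$ has an analytic density on the axis, equal to $12b$ at $0$.

The next lemma is a Liouville statement for the thin problem studied in [Sc].

**Lemma 4.** *Let $v$ be continuous with $|v|\le C(1+|z|)^{13/4}$. Suppose $\nu=\Delta^2v$ is a nonzero positive measure on the real axis, $v\ge0$ on that axis, and $v=0$ on $\operatorname{supp}\nu$. Then $\operatorname{supp}\nu$ is an interval, and (4) holds with $b>0$ about some interior point of it.*

*Proof.* It suffices to show that $g=v(\cdot,0)$ vanishes on the convex hull of $\operatorname{supp}\nu$ and that $\nu$ has no atoms. We may assume $v$ is even in $y$.

The function $y\Delta v-2v_y$ has Laplacian $y\nu=0$. By oddness and (2), it equals $y(\alpha+\beta x)$. Put $\phi=\Delta v+\alpha+\beta x$. This function is subharmonic and even, and $\phi(x,0)=2g''(x)$. The last identity follows by writing $v$ locally as $\Gamma*\nu$ plus a smooth function, because $y\Delta\Gamma-2\Gamma_y=y/4\pi$ and, on the axis, $2\Gamma_{xx}-\Delta\Gamma=1/4\pi$.

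At a zero of $g$ we have $\phi\ge0$, since otherwise $g$ is strictly concave nearby. So $\nu$ has no atoms. A point where a logarithmic potential is finite is a Lebesgue point of its trace on any line through that point. Consequently a zero of $g$ with $\phi>0$ is isolated. Hence $\phi=0$ on $\operatorname{supp}\nu$. It follows that $\phi$ is continuous and $\phi^\pm$ are subharmonic. By (2), $\phi=O(|z|^{5/4})$.

Suppose $g\not\equiv0$ in a bounded gap of the support. Since $g=g'=0$ at its ends, $\phi$ has signs $+,-,+$ at three successive points of the gap. If the outer two were in one nodal domain, a path joining them in the closed upper half-plane, together with its reflection, would enclose a negative nodal domain. So there are three nodal domains, contrary to Lemma 2. ∎

## 4. Proof of Theorem B

Let $u$ be a cubic solution. For a nonzero affine function $\ell$ and $c\ge0$, set
$$h=h_{\ell,c}=\ell\,(w+c)-2\nabla\ell\cdot\nabla u .$$
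Then
$$\Delta h=\ell\mu,\qquad h=\ell\,(w+c)\ \text{ on }\Lambda. \tag{5}$$
Since $w+c\ge0$ on $\Lambda$, both $h^+$ and $h^-$ are subharmonic.

**Proposition 5.** *If $p\notin\Lambda$ and $h(p)=0$, $\nabla h(p)=0$, then $h$ vanishes on the component of $\mathbb C\setminus\Lambda$ containing $p$.*

*Proof.* Suppose not, and take $p=0$. At least four sectors of alternating sign meet at $0$. They lie in distinct nodal domains, since a path joining two of the same sign would enclose a bounded nodal domain. As $h=O(|z|^2)$, Lemma 2 shows that there are exactly four nodal domains $D_1,\dots,D_4$. It also shows that $\ell$ is nonconstant, so we may assume $\nabla\ell=e_2$.

*The blow-down.* For $v_j=|h|\mathbf 1_{D_j}$, the quantity $J$ has a finite positive limit at infinity. Along a sequence $R\to\infty$, the functions $R^{-3}u(R\,\cdot)$ converge to a cubic solution $V$, with measure $\nu$. The functions $R^{-2}v_j(R\,\cdot)$ converge in $L^2_{\rm loc}$ to subharmonic functions $V_j$ for which $J$ is a positive constant. Thus
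$$h_\infty:=y\Delta V-2V_y=\sum\pm V_j$$
is a nonzero multiple of $r^2|\sin2(\vartheta-\vartheta_0)|$ on each of four quadrants.

*The signs alternate.* Apply Lemma 2 in $B_R$ to $|h|$ restricted to the components of $D_j\cap B_R$ containing the sectors at $0$. Each restriction has supremum at least $c_0R^2$, with $c_0>0$ independent of $R$. So a path in $D_j\cap\overline B_R$ joins $0$ to a point $z_j\in\partial B_R$ with $v_j(z_j)\ge c_0R^2$. These paths meet only at $0$, so they preserve cyclic order. By the submean inequality, $V_j\ge c_0$ at each limit point of $z_j/R$. This proves the alternation.

*The measure $\nu$ lies on the real axis.* We have $\Delta h_\infty=y\nu$. Off the axis, $\nu$ can therefore only consist of constant densities on the four dividing rays. Suppose such a ray carries mass, and let $s$ be the signed distance to it. On the ray $V$ and $\nabla V$ vanish, and $h_\infty=0$ gives $\Delta V=0$. On the two sides,
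$$V=b_\pm|s|^3+O(s^4),\qquad h_\infty=6y\,b_\pm|s|+O(s^2),\qquad b_\pm\ge0.$$
This contradicts the fact that $h_\infty$ changes sign with nonzero one-sided slopes.

It follows that $h_\infty$ is harmonic, so $h_\infty=\alpha xy+\beta(x^2-y^2)\not\equiv0$. On $\operatorname{supp}\nu$ we have $h_\infty=0$, and $V_{xx}=0$ because the support has no isolated points. Hence
$$\beta x^2=0,\qquad \alpha x=\partial_yh_\infty=-V_{yy}\le0\qquad\text{on }\operatorname{supp}\nu .$$
So $\operatorname{supp}\nu$ lies in a half-line. Lemma 3 gives $h_\infty=o(|z|^2)$, a contradiction. ∎

If $\Lambda$ lies in a line, Lemma 4 proves Theorem B. Assume from now on that it does not.

For $p\notin\Lambda$, consider the linear map $(\ell(p),\nabla\ell)\mapsto(h(p),\nabla h(p))$. Its determinant is
$$\mathcal W_c=\det\begin{pmatrix}w+c&-2\nabla u^T\\ \nabla w&cI-2A\end{pmatrix}=(w+c)(c^2-4\lambda^2)+2\nabla w\cdot(cI+2A)\nabla u. \tag{6}$$
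By Proposition 5, if $\mathcal W_c(p)=0$, then some $h_{\ell,c}$ vanishes on the component $\Omega$ of $\mathbb C\setminus\Lambda$ containing $p$.

**Step 1: $\mathcal W_c>0$ for all $c>0$, and $D^2u=0$ on $\Lambda$.**

Suppose $h_{\ell,c}=0$ on a component $\Omega$, with $c>0$. By (5), $\ell=0$ on $\partial\Omega$, so we may take $\ell=y$. Since $\Lambda$ is not contained in a line, $\Omega$ is a half-plane. On its boundary, $h=0$ gives $u_{yy}=c>0$. So $\Lambda$ coincides with the axis in a neighbourhood of the axis, and $h$ is harmonic there. Thus $h$ vanishes on the adjacent component too, which is then the opposite half-plane. This makes $\Lambda$ a line, a contradiction.

Hence $\mathcal W_c\ne0$ for $c>0$. As a polynomial in $c$ it is monic, so it is positive.

If $D^2u(z_0)\ne0$ at some $z_0\in\Lambda$, rotate so that $D^2u(z_0)=\operatorname{diag}(0,\kappa)$. For small $s>0$, the disc of radius $s/2$ about $p=z_0+is$ misses $\Lambda$. Continuity of $w$ gives $|\nabla w(p)|=o(1/s)$, while $|\nabla u(p)|=O(s)$. Therefore $\mathcal W_c(p)\to(\kappa+c)(c^2-\kappa^2)$, which is negative for $c<\kappa$. This is impossible.

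Now fix a component $\Omega$ of $\mathbb C\setminus\Lambda$ on which $u\not\equiv0$.

**Step 2: either $\Omega$ is a half-plane, or $\mathcal W_0\ne0$ throughout $\Omega$.**

We use Radó's theorem: a continuous function that is holomorphic off its zero set is holomorphic.

First, $w$ is nonconstant on $\Omega$. Otherwise $w=0$ there by Step 1. Then $\mathbf 1_\Omega\partial u$ would be entire and vanish on the nondiscrete set $\Lambda$, forcing $u=0$ on $\Omega$.

So if $h_{\ell,0}=0$ on $\Omega$, we may take $\ell=y$. Differentiating gives $y\,\partial w=2i\,\partial^2u$, and the right side tends to zero at $\partial\Omega$. Thus $\mathbf 1_\Omega\partial w$ is holomorphic in $\{y>0\}$ and in $\{y<0\}$. In a half-plane that meets $\Omega$ its zeros are discrete, so that half-plane misses $\Lambda$. Hence $\Omega$ is a half-plane.

In Steps 3 and 4 we assume $\mathcal W_0\ne0$ on $\Omega$. Then $\lambda>0$ by (6). If $e$ is a unit eigenvector of $A$ with eigenvalue $\lambda$, then
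$$0<\mathcal W_{2\lambda}=8\lambda\,(\partial_ew)(\partial_eu).$$
So $e$ can be chosen as a smooth field on $\Omega$ with
$$\partial_eu>0,\qquad\partial_ew>0. \tag{7}$$
In particular, neither $u$ nor $w$ has a critical point in $\Omega$, and $u>0$ there.

**Step 3: $\Omega$ is simply connected or is the complement of a compact connected set.**

Suppose a Jordan curve in $\Omega$ surrounds a boundary point of $\Omega$. For small $s_0>0$, the set $\{u=s_0\}\cap\Omega$ then contains a smooth Jordan curve $\gamma_{s_0}$. The function $u$ increases outward across it, since otherwise $u\mathbf 1_\Omega$ would have a positive local maximum inside.

Flow $\gamma_{s_0}$ along $\dot z=e/\partial_eu$ to obtain curves $\gamma_s\subset\{u=s\}$. Backward trajectories stay inside $\gamma_{s_0}$. They exist for all $s>0$ and approach $\partial\Omega$, where $w=0$, as $s\to0$. By (7), $w>0$ on every $\gamma_s$. Along trajectories,
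$$\frac d{ds}|\nabla u|^2=w+2\lambda>0.$$
Thus $|\nabla u|\ge m:=\min_{\gamma_{s_0}}|\nabla u|>0$ on the annulus between $\gamma_{s_0}$ and $\gamma_s$, for $s>s_0$. Steepest descent shows that $\gamma_s$ lies within distance $(s-s_0)/m$ of $\gamma_{s_0}$. So the flow exists for all $s$.

The union of the curves $\gamma_s$ is open and closed in $\Omega$. The union over $s>s_0$ is open and closed in the exterior of $\gamma_{s_0}$. Hence $\Omega$ is an annulus containing that exterior, as claimed.

**Step 4: identification of $\Omega$.**

Put $H=zw-4\bar\partial u=h_{x,0}+ih_{y,0}$. Both $w$ and $H$ are harmonic in $\Omega$ and vanish on $\partial\Omega$, and
$$\partial H=z\,\partial w. \tag{8}$$

*Compact complement.* Let $\psi$ map $\{|\zeta|>1\}$ conformally onto $\Omega$, fixing infinity. The measure $\mu$ is finite, so (3) and (2) give $w=O(\log|z|)$ and $H=O(|z|\log|z|)$. Therefore
$$w\circ\psi=c\log|\zeta|,\qquad H\circ\psi=c_0\log|\zeta|+c_1(\zeta-1/\bar\zeta)+c_2(\bar\zeta-1/\zeta),$$
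with $c\neq0$. By (8), $\psi=(c_0+2c_1\zeta+2c_2/\zeta)/c$. So $\Omega$ is the exterior of an ellipse.

*Simply connected case.* Let $\psi$ map the unit disc conformally onto $\Omega$. It has finite radial limits almost everywhere, and $|\psi|\le C(1-|\zeta|)^{-2}$. Let $k$ be one of $w,\operatorname{Re}H,\operatorname{Im}H$.

The function $k\circ\psi$ is unbounded near at most four boundary points. Otherwise, separate five such points by radii on which $\psi$ is bounded. For large $L$, the restrictions of $(|k|-L)^+$ to the five image sectors contradict Lemma 2.

Near every other boundary point, $k\circ\psi$ is bounded and has radial limit zero almost everywhere. Its boundary distribution, which exists by the growth bound, is therefore finitely supported.

Now use the upper half-plane as the parameter domain. We have shown that $k\circ\psi=\operatorname{Im}R_k$, where $R_k$ is a real rational function with poles only in $\mathbb R\cup\{\infty\}$. By (8),
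$$\psi=\frac{R_{\operatorname{Re}H}'+iR_{\operatorname{Im}H}'}{R_w'}. \tag{9}$$

For large $L$, the set $\{|w|>L\}\cap\Omega$ has $\deg R_w$ components. Lemma 2 gives $\deg R_w\le2$. Also $R_w'\ge0$ on $\mathbb R$. Otherwise $u$ would be positive and superharmonic next to an analytic boundary arc on which $u$ and $\nabla u$ vanish, contrary to Hopf's lemma.

By (7), $R_w$ has no nonreal critical points. If its degree were two, it would have two simple critical points on $\mathbb R\cup\{\infty\}$, and $R_w'$ would change sign. So $R_w$ is a Möbius automorphism of the half-plane, and we may take $R_w(\zeta)=\zeta$.

Since $w$ is locally bounded, $\psi$ has a pole at infinity. By (9), its finite poles are real and have order at least two. A boundary pole of order $j$ accounts for an angle tending to $j\pi$ on large circles in the image. Univalence therefore bounds the sum of the orders by two. So $\psi$ is a polynomial of degree at most two, and $\Omega$ is a half-plane or the exterior of a parabola. Slit domains are excluded in both cases because $\Lambda$ is not contained in a line.

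Two domains of these types can be disjoint only if both are half-planes. On the other components $u$ vanishes, so $\Lambda$ is the union of the boundaries of these domains. This proves Theorem B. ∎

## 5. Contact points of rank one

For a polynomial $q$, let $\|q\|$ be the sum of the absolute values of its coefficients.

**Lemma 6.** *There is $\delta_0>0$ with the following property. Let $u$ be a solution in $B_2$, let $\deg q\le2$, and suppose*
$$\big|u-\kappa y^2-yq-|y|^3\big|\le\delta_0,\qquad |f|\le\delta_0,\qquad(1+\|q\|)^2\le\delta_0\kappa .$$
*Then $\mu|_{B_1}$ is rectifiable.*

*Proof.* Centre the coordinates at any point of $\Lambda\cap B_1$. Consider models
$$P=\kappa\ell^2+\ell q+b|\ell|^3,\qquad \ell\text{ affine},\quad|\nabla\ell|=1,\quad\tfrac12\le b\le2,$$
satisfying, on $B_1$,
$$|u-P|\le\varepsilon\le\delta,\qquad |f|\le\delta\varepsilon,\qquad(1+\|q\|)^2\le\delta\varepsilon^2\kappa. \tag{10}$$
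We claim that there are universal $\rho,\delta>0$ such that $\rho^{-3}u(\rho\,\cdot)$ satisfies (10) with $\rho^{1/4}\varepsilon$ in place of $\varepsilon$, for a model whose $b$ and $\nabla\ell$ have changed by $O(\varepsilon)$. By compactness, it suffices to prove this along a subsequence of any sequence with $\delta\to0$.

We have $P\ge-\|q\|^2/4\kappa\ge-\delta\varepsilon^2$. At contact points $\kappa\ell^2\le3\varepsilon$, so $\ell=o(\varepsilon)$ there. Applying (2) to $u-\kappa\ell^2-\ell q$ bounds $\mu$ locally.

Put $v=(u-P)/\varepsilon$ and $\mu_0=\Delta^2P=12b\,\mathcal H^1|_{\{\ell=0\}}$. Since $u\mu=P\mu_0=0$,
$$\varepsilon^2v\,\Delta^2v=-P\mu-u\mu_0+\varepsilon fv .$$
Multiply by the fourth power of a cutoff and integrate by parts. This gives
$$\|v\|_{H^2(B_{3/4})}^2+\varepsilon^{-2}\int_{B_{3/4}}u\,d\mu_0\le C .$$
In particular $\int_{B_{3/4}}|v|\,d\mu_0\le C\varepsilon$. Also $\ell\Delta^2v=\ell(\mu+f)/\varepsilon\to0$. So a subsequence of $v$ converges uniformly in $B_{3/4}$ to a function to which (4) applies, relative to the limiting line. On $B_\rho$ we obtain
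$$u=\kappa\ell^2+\ell(q+\varepsilon\tilde q)+(b+\varepsilon\tilde b)|\ell|^3+O(\varepsilon\rho^4)+o(\varepsilon),$$
with $\tilde q$ and $\tilde b$ bounded.

Write $q+\varepsilon\tilde q=q'+m$, with $q'$ homogeneous quadratic and $m$ affine. Complete the square by setting $\ell^*=\ell+m/2\kappa$, $\ell'=\ell^*/|\nabla\ell^*|$ and $\kappa'=\kappa|\nabla\ell^*|^2$. The errors this creates are $O((1+\|q\|)^2/\kappa)=o(\varepsilon)$. Hence
$$u=\kappa'\ell'^2+\ell'q'+(b+\varepsilon\tilde b)|\ell'|^3+O(\varepsilon\rho^4)+o(\varepsilon).$$
Here $\kappa'\ge\kappa/2$ and $(1+\|q'\|)^2\le2(1+\|q\|)^2$. Rescaling preserves $q'$, divides $\kappa'$ by $\rho$, and multiplies $f$ by $\rho$. The claim follows once $C\rho\le\rho^{1/4}/2$ and $4\rho\le\rho^{1/2}$.

For $\delta_0\ll\delta^3$ we can start with $\varepsilon=\delta$ and iterate. The changes are summable, so $b$ stays in $[\frac12,2]$ and the directions converge. Thus at every $z\in\Lambda\cap B_1$ we have $\mu(B_r(z))\le Cr$ for small $r$, and $\Lambda$ has a tangent line. The first fact gives $\mu\ll\mathcal H^1$, and the second gives countable rectifiability [M, Chapters 6 and 15]. ∎

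Every Radon measure $\mu$ has a largest rectifiable part $\mu^{\rm r}$, and $\mu-\mu^{\rm r}$ is singular with respect to it. Call a sequence of solutions $u_k$, on discs exhausting the plane, *null* if
$$\|f_k\|_{L^\infty(B_R)}+\mu_k^{\rm r}(B_R)\to0\qquad\text{for every }R .$$

**Lemma 7.** *If a null sequence converges locally uniformly to a cubic solution $u$, then $D^2u=0$ on $\Lambda$.*

*Proof.* Otherwise, by Step 1 of Section 4 and Lemma 4, $\Lambda$ is an interval. It has an interior point where both $D^2u$ and the density of $\mu$ are nonzero. About that point,
$$u=\kappa y^2+yq+b|y|^3+O(|z|^4),$$
with $\kappa,b>0$ and $q$ homogeneous quadratic. For small fixed $\rho$ and large $k$, Lemma 6 applies to $u_k(\rho\,\cdot)/(b\rho^3)$. So $\mu_k(B_\rho)=\mu_k^{\rm r}(B_\rho)\to0$, although $\mu(B_\rho)>0$. ∎

## 6. Contact points of rank zero

**Proposition 8.** *If a null sequence converges locally uniformly to a cubic solution, then the measure of the limit is zero.*

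*Proof.* Suppose not. By Theorem B, the limiting support is an analytic curve apart from possible endpoints. The limit is analytic up to it from each side, and its Hessian vanishes there by Lemma 7. Blow up at a point of positive density and take a diagonal sequence. We obtain a null sequence with
$$u_k\to\tfrac16y_+^3+b\,y_-^3,\qquad b\ge0.$$
We will show that $\mu_k^{\rm r}(B_{10})$ is bounded below. We often omit the index $k$, and $o(1)$ refers to $k\to\infty$.

Project $\mu|_{B_{10}}$ and $\mu^{\rm r}|_{B_{10}}$ onto the real axis and apply the weak $(1,1)$ maximal inequality. We find a constant $M$ and sets $E_k\subset(-1,1)$ with $|E_k|\ge1$ such that
$$\mu(B_r(z))\le Mr,\qquad\mu^{\rm r}(B_r(z))\le o(1)\,r \tag{11}$$
whenever $\operatorname{Re}z\in E_k$ and $B_r(z)\subset B_{10}$.

For $t\in E_k$, let $L_t$ be the maximal vertical segment descending from $t+i$ on which
$$u>0,\qquad|\nabla w-e_2|<\tfrac1{10}.$$
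Put $d=d(z)=\operatorname{dist}(z,\{u=0\})$ and $n=\nabla w(z)$, and define the flatness
$$\eta(z)=\sup_{|\xi|\le1}\Big|d^{-3}u(z+d\xi)-\tfrac{|n|}6\big(1+\xi\cdot\tfrac n{|n|}\big)^3\Big| .$$
On compact subsets of the upper half-plane, $\eta\to0$. When $\eta$ and $f$ are small, interior estimates give $C^3$ closeness to the model on $|\xi|\le\frac34$. In particular, at such points of $L_t$,
$$0.8\,d\le w\le1.2\,d. \tag{12}$$

**Step 1: $\eta\to0$ uniformly on $\bigcup_tL_t$.**

Otherwise fix a small $\eta_0>0$. Along a subsequence, let $z_k$ be the highest point of some $L_t$ at which $\eta=\eta_0$. Above $z_k$ we have (12) and $w_y\ge0.9$. Since $\limsup\operatorname{Im}z_k\le0$, it follows that $d_k=d(z_k)\to0$.

By (11) and (3), the functions $d_k^{-3}u_k(z_k+d_k\,\cdot)$ form a null sequence, and a subsequence converges to a cubic solution $V$. By (12), the ray $\{is:s\ge0\}$ misses the support of $\Delta^2V$, and $\Delta V(is)\ge0.9s$.

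Lemma 3 and Theorem B now show that this support is a line or two parallel lines. By Lemma 7, $\Delta V$ vanishes on it. A harmonic function of linear growth that vanishes on both sides of a strip is zero in the strip. So the component containing the ray is a half-plane $\Pi$.

In $\Pi$ we have $\Delta V=a\operatorname{dist}(\cdot,\partial\Pi)$ with $a>0$. The zero Cauchy data then give $V=\frac a6\operatorname{dist}(\cdot,\partial\Pi)^3$. Finally, $B_1\subset\Pi$ and $V$ has a zero on $\partial B_1$, so $\operatorname{dist}(0,\partial\Pi)=1$. Thus $\eta(z_k)\to0$, a contradiction.

**Step 2: a Lipschitz domain.**

Define
$$\varphi(x)=\min\Big\{\tfrac12,\ \inf_{z\in\bigcup L_t}\big(\operatorname{Im}z-\tfrac14d(z)+4|x-\operatorname{Re}z|\big)\Big\},$$
$$D=\{|x|<2,\ \varphi(x)<y<2\}.$$
The function $\varphi$ is $4$-Lipschitz, and (12) gives $\varphi\ge-1$.

Let $Z$ be the union of the segments $L_t$ and the rectangle $[-2,2]\times[\frac12,2]$. The discs $B_{d(z)/2}(z)$, $z\in Z$, cover $D$. Indeed, the part of the cone defined by $z$ that lies below $z$ is within distance $5d(z)/16$ of $z$. At height $s$ above $z$, the cone has half-width $d(z)/16+s/4$, while $d(z+is)\ge0.6\,d(z)+0.7s$ by (12).

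Let $D'=\bigcup_{z\in Z}B_{3d(z)/4}(z)$.

**Step 3: two holomorphic functions.**

On $D'$ put
$$G=2i\,\partial w,\qquad S=\bar z-\frac{4\,\partial^2u}{\partial w}.$$
Then
$$\bar\partial G=\tfrac i2f=o(1),\qquad\bar\partial S=\frac{f\,\partial^2u}{(\partial w)^2}=o(1)\,d .$$
For the model $\frac a6(\operatorname{Im}(e^{-i\tau}z)-s)^3$, direct calculation gives $G=ae^{-i\tau}$ and $S=e^{-2i\tau}z+\text{const}$. So by Step 1, for $z\in Z$ and $\zeta\in B_{3d(z)/4}(z)$,
$$G(\zeta)=G(z)+o(1),\qquad S(\zeta)=\frac{G(z)}{\overline{G(z)}}\,\zeta+\text{const}+o(d(z)).$$

Subtract the Cauchy transforms of $\mathbf 1_{D'}\bar\partial G$ and $\mathbf 1_{D'}\bar\partial S$ to obtain holomorphic functions $G_0$ and $S_0$ on $D'$. The first transform is uniformly $o(1)$. The second has oscillation $o(d(z))$ on each of these discs. To see this, split the integral at $|\zeta-z|=2d(z)$ and use $d(\zeta)\le d(z)+|\zeta-z|$. Cauchy's estimate now gives, uniformly on $D$,
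$$G_0=G+o(1),\qquad S_0'=G/\overline G+o(1).$$

Take principal logarithms and set
$$\Phi=\log S_0',\qquad\Psi=\log G_0-\tfrac12\Phi .$$
These functions are holomorphic on $D$. Uniformly, $\operatorname{Re}\Phi=o(1)$ and $\operatorname{Im}\Psi=o(1)$. Also $\Phi(i)$ and $\Psi(i)$ tend to zero.

For a holomorphic function $F$ on a bounded Lipschitz domain, the nontangential maximal function satisfies
$$\|N(F-F(i))\|_{L^2(\partial D)}\le C\sup_D|\operatorname{Re}F|.$$
The constant depends only on the Lipschitz geometry and the position of the base point. This follows from Dahlberg's equivalence of maximal functions and area integrals [D], since conjugate harmonic functions have the same area integral.

Apply this estimate to $\Phi$ and $i\Psi$. For large $k$ we obtain compact sets $E_k'\subset E_k$ with $|E_k'|\ge\frac12$ such that $|\nabla w-e_2|\le\frac1{20}$ on $L_t$ for every $t\in E_k'$.

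**Step 4: rectifiable mass.**

For $t\in E_k'$, maximality forces the lower endpoint $z_t$ of $L_t$ to be a contact point. It lies in $\overline D\setminus D$, so it lies on the graph of $\varphi$. By (11), $\mu(B_r(z_t))\le Mr$ for small $r$. Hence the restriction of $\mu$ to $T=\{z_t:t\in E_k'\}$ is rectifiable.

There is $c>0$ such that $\mu(B_{2d(z)}(z))\ge c\,d(z)$ on all the segments, for large $k$. Otherwise, by (3) and Step 1, a limit of rescalings would be nonnegative and biharmonic in $B_2$, and equal in $B_1$ to a positive multiple of $(1+\xi\cdot e)^3$ for a unit vector $e$. Analytic continuation makes this impossible.

Since $d(z)\ge0.7|z-z_t|$ on $L_t$, the upper linear density of $\mu$ is bounded below on $T$. By the density theorem [M, Theorem 6.9],
$$\mu_k^{\rm r}(B_{10})\ge\mu_k(T)\ge c'\mathcal H^1(T)\ge c'/2 .$$
This contradicts nullity. ∎

## 7. Proof of Theorem A

Put $\Theta(z)=\limsup_{r\to0}\mu(\overline B_r(z))/r$.

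**Step 1: $\Theta=0$ almost everywhere with respect to $\mu-\mu^{\rm r}$.**

Otherwise, by differentiation of measures, there is a point, say $0$, with $\Theta(0)\in(0,\infty]$ and $\mu^{\rm r}(B_r)=o(\mu(B_r))$. Choose $r_0>0$ and $r_k\to0$ such that $a_k=\mu(\overline B_{r_k})/r_k$ is bounded below and
$$\mu(\overline B_s)\le2a_ks\qquad(r_k\le s\le r_0).$$
If $\Theta(0)=\infty$, such radii are found by nearly maximizing the ratio on $[\epsilon,r_0]$ and letting $\epsilon\to0$. Decreasing $r_k$ until $\partial B_{r_k}$ meets $\Lambda$ preserves these properties.

Let $u_k=u(r_k\,\cdot)/(a_kr_k^3)$, rotated so that $0$ and $1$ are contact points, and put $R_k=r_0/r_k$. This is a null sequence. On $B_{R_k}$,
$$u_k\le CR_k^3,\qquad|f_k|\le C/R_k,\qquad\mu_k(\overline B_1)=1,\qquad\mu_k(B_s)\le2s\quad(s\ge1).$$
If $N_k=\sup_{B_1}u_k$ has a bounded subsequence, (3) gives a cubic limit with nonzero measure. This contradicts Proposition 8. So $N_k\to\infty$.

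Put $R=\min(N_k,R_k/2)$. Then $u_k\le CR^3$ on $B_R$, by (3) or by the bound above. We claim that there is a cubic polynomial $P_k$, with third-order coefficients $O(\log N_k)$, such that
$$|u_k-P_k|\le Cs^3\log(2s)\quad\text{on }B_s,\qquad1\le s\le R/2. \tag{13}$$

To prove this, let $\sigma=(\mu_k+f_k)|_{B_R}$. Subtract from $u_k$ the potential of $\sigma$ with kernel $\frac1{8\pi}|z|^2\log(|z|/R)$. The difference is biharmonic and $O(R^3)$. Its cubic Taylor polynomial has bounded third-order coefficients and remainder $O(|z|^4/R)$.

Replacing the kernel by $\Gamma$ changes the potential by a quadratic polynomial. For $|\zeta|>1$, subtract from $\Gamma(z-\zeta)$ its cubic Taylor polynomial at $z=0$. The third-order coefficients are $O(1/|\zeta|)$, and the remainder is $O(\min\{|z|^3/|\zeta|,|z|^4/|\zeta|^2\})$. Integrating and using $|\sigma|(B_s)\le Cs$ for $s\ge1$ proves (13).

By (13), a subsequence of $u_k/N_k$ converges to a nonnegative quadratic polynomial. It vanishes at $0$ and $1$ and has supremum one on $B_1$, so it is $y^2$.

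By (2), $u_k-P_k$ is locally bounded in $C^1$. Hence $P_k$ and $\nabla P_k$ are bounded at $0$ and $1$. It follows that $P_k(x,0)$ has bounded coefficients, and that $\partial_yP_k(x,0)$ has coefficients $O(\log N_k)$. Therefore
$$u_k=\kappa_ky^2+yq_k+v_k,\qquad\kappa_k/N_k\to1,\qquad\deg q_k\le2,\qquad\|q_k\|=O(\log N_k).$$
Along a subsequence, $v_k\to v$ in $C^1_{\rm loc}$, where $v=O(|z|^3\log|z|)$ at infinity and $\Delta^2v=\lim\mu_k\ne0$.

On the real axis $v\ge0$. At contact points in a fixed disc, the equation $\partial_yu_k=0$ gives $y=O(\log N_k/N_k)$, and then $u_k=0$ gives $v_k=o(1)$. So $v$ satisfies the hypotheses of Lemma 4.

Centre at a point where (4) holds for $v$ with $b>0$. For small fixed $\rho$ and large $k$, Lemma 6 applies to $u_k(\rho\,\cdot)/(b\rho^3)$, because $(\log N_k)^2=o(\kappa_k)$. Thus $\mu_k$ is rectifiable in a fixed disc of positive limiting mass. This contradicts nullity.

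**Step 2: $\mu|_{\{\Theta=0\}}$ is absolutely continuous.**

By the density theorem, this measure vanishes on sets of $\sigma$-finite length. Contact points with $D^2u\ne0$ lie locally on $C^1$ curves $\{\partial_eu=0\}$. So it suffices to show that $\mu(K)=0$ whenever $K\subset\{\Theta=0,\ w=0\}$ is compact, has zero area, and lies in a disc $B\Subset O$.

We use Wolff's theorem [W]: harmonic measure of any planar domain with nonpolar complement is carried by a set of $\sigma$-finite length.

Take $\chi\in C_c^\infty(B)$ equal to one near $K$. Since $w$ is continuous, $\mu$ has locally finite logarithmic energy and $w\in H^1_{\rm loc}$. Thus $\chi w\in H^1_0(B\setminus K)$, and
$$\Delta(\chi w)=\mu|_K+\sigma,$$
where $\sigma$ is a signed measure of finite energy with $|\sigma|(K)=0$.

Given $\xi\in C_c^\infty(B)$, test this equation with the harmonic replacement of $\xi$ in $B\setminus K$. That replacement is orthogonal to $\chi w$ for the Dirichlet product. We obtain
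$$\mu|_K=-\int\omega_{B\setminus K}^z\big|_K\,d\sigma(z),$$
where $\omega$ denotes harmonic measure. By Wolff's theorem, applied to the countably many components of $B\setminus K$, the measure $\mu|_K$ is carried by a set of $\sigma$-finite length. Hence $\mu(K)=0$.

**Step 3: the density.**

Steps 1 and 2 show that $\mu-\mu^{\rm r}$ is absolutely continuous. When $\Delta w$ is a measure, its absolutely continuous part vanishes almost everywhere on each level set of $w$ [APR]. Almost every contact point has $w=0$, and $\Delta w=f+\mu$. So the density of $\mu-\mu^{\rm r}$ is $-f\mathbf 1_{\{u=0\}}$. ∎

## 8. Proof of Theorem C

On $\mathbb R^{n-1}\times\mathbb R$ let
$$u_0(x',t)=|x'|^2+e^{-1/t^2}\sin^2(1/t).$$
Choose disjoint closed balls $\overline{B^j}\subset\{t>0\}$ centred at the zeros $p_j=(0,1/(j\pi))$, each containing no other zero.

Fix $j$. For small $\varepsilon>0$, let $v_\varepsilon$ minimize $\int|\Delta v|^2$ over $v\in H^2_0(B^j)$ subject to $u_0-\varepsilon+v\ge0$. Comparison with $\varepsilon$ times a cutoff gives $\|v_\varepsilon\|_{H^2}=O(\varepsilon)$. The measure $\mu_j=\Delta^2v_\varepsilon\ge0$ is nonzero, because $v=0$ is not admissible.

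Boggio's positivity of the clamped Green function of a ball gives $v_\varepsilon\ge0$. So $\mu_j$ is supported in $\{u_0\le\varepsilon\}$, and $v_\varepsilon\to0$ smoothly on compact subsets of $B^j\setminus\{p_j\}$.

Take $\chi_j\in C_c^\infty(B^j)$ with $0\le\chi_j\le1$ and $\chi_j=1$ near $p_j$. Choose $\varepsilon_j$ so small that $\chi_j=1$ near $\operatorname{supp}\mu_j$ and $g_j=\chi_j(v_{\varepsilon_j}-\varepsilon_j)$ satisfies
$$\Delta^2g_j=\mu_j+f_j,\qquad f_j\in C_c^\infty(B^j),\qquad\|g_j\|_{H^2}+\|f_j\|_{C^j}\le2^{-j}.$$
Then $u=u_0+\sum g_j$ is nonnegative, and $f=\Delta^2u_0+\sum f_j$ is smooth. Summing the variational inequalities for the $v_{\varepsilon_j}$ gives
$$\int(\Delta u\,\Delta\xi-f\xi)\ge0$$
for all compactly supported $\xi\in H^2$ with $u+\xi\ge0$. Choose a smooth $\psi$ with $\Delta^2\psi=-f$. Then $u+\psi$ solves the biharmonic obstacle problem with obstacle $\psi$ and its own boundary data.

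Suppose $u$ were $C^2$ near $0$. Since $u=u_0$ for $t<0$, we would have $D^2_{x'}u(0)=2I$. Near $0$, the contact set would then lie on the $C^1$ curve $\{\nabla_{x'}u=0\}$, which is polar because $n\ge3$. But $\Delta u$ is bounded there and has Laplacian $f+\sum\mu_j$, so $\sum\mu_j$ cannot charge a polar set. This contradicts $\mu_j\ne0$ for all $j$. ∎

## References

[A] G. Aleksanyan, *Regularity of the free boundary in the biharmonic obstacle problem*, Calc. Var. PDE 58 (2019); arXiv:1603.06819.

[APR] L. Ambrosio, A. Ponce, R. Rodiac, *Critical weak-$L^p$ differentiability of singular integrals*, Rev. Mat. Iberoam. 36 (2020).

[BK] M. Bergounioux, K. Kunisch, *On the structure of Lagrange multipliers for state-constrained optimal control problems*, Systems Control Lett. 48 (2003).

[CCK] E. Casas, C. Clason, K. Kunisch, *Approximation of elliptic control problems in measure spaces with sparse solutions*, SIAM J. Control Optim. 50 (2012).

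[CF] L. Caffarelli, A. Friedman, *The obstacle problem for the biharmonic operator*, Ann. Scuola Norm. Sup. Pisa (4) 6 (1979), 151–184.

[CMV] E. Casas, M. Mateos, B. Vexler, *New regularity results and improved error estimates for optimal control problems with state constraints*, ESAIM COCV 20 (2014).

[CS] C. Clason, A. Schiela, *Optimal control of elliptic equations with positive measures*, ESAIM COCV 23 (2017); arXiv:1702.07528.

[D] B. Dahlberg, *Weighted norm inequalities for the Lusin area integral and the nontangential maximal functions for functions harmonic in a Lipschitz domain*, Studia Math. 67 (1980).

[DH] D. Danielli, A. Haj Ali, *A survey on obstacle-type problems for fourth order elliptic operators*, arXiv:2211.09311.

[F] J. Frehse, *On the regularity of the solution of the biharmonic variational inequality*, Manuscripta Math. 9 (1973).

[M] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

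[PV] K. Pieper, B. Vexler, *A priori error analysis for discretization of sparse elliptic optimal control problems in measure space*, SIAM J. Control Optim. 51 (2013).

[Sa] M. Sakai, *Null quadrature domains*, J. Analyse Math. 40 (1981).

[Sc] B. Schild, *On the coincidence set in biharmonic variational inequalities with thin obstacles*, Ann. Scuola Norm. Sup. Pisa (4) 13 (1986), 559–616.

[W] T. Wolff, *Plane harmonic measures live on sets of $\sigma$-finite length*, Ark. Mat. 31 (1993).
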